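\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,9in}]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\p}{\partial}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Isotropic media among anisotropic media]{Uniqueness of inhomogeneous isotropic elastic media in the class of all anisotropic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

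\begin{document}

\begin{abstract}
We consider the inverse boundary value problem for the elastic wave equation in three dimensions. We prove that a smooth isotropic medium, with variable Lam\'e parameters and density, is determined by its Dirichlet-to-Neumann map among all smooth anisotropic media, provided that some function is strictly convex for both of its wave speeds. No closeness, symmetry or geometric condition is imposed on the second medium. We also give a local version with partial data. The proof uses a Carleman weight that is shared between two waves of the isotropic medium.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We study the inverse boundary value problem for elastic waves in a body that is not known in advance to be isotropic. Let $\Omega\subset\R^3$ be a bounded open set with smooth boundary. A \emph{medium} is a pair $m=(\bC,\rho)$, smooth on $\ol\Omega$, where $\rho>0$ is the density and the stiffness tensor $\bC(x)$ is a positive definite symmetric linear map on real symmetric $3\times3$ matrices. A medium thus consists of $21+1$ functions. Given $g\in C_c^\infty(\p\Omega\times(0,\infty);\R^3)$, let $U$ solve
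\begin{equation}\label{eq:wave}
\left\{\begin{aligned}
&\rho\,\p_t^2U-\divr(\bC\nabla^sU)=0\ \text{ in }\Omega\times\R,\\
&U|_{\p\Omega\times\R}=g,\qquad U|_{\{t<0\}}=0,
\end{aligned}\right.
\end{equation}
where $\nabla^s$ is the symmetric gradient. The Dirichlet-to-Neumann map $\Lambda_m$ sends $g$ to the traction of $U$ on $\p\Omega\times(0,\infty)$.

A medium $m_0=(\bC_0,\rho_0)$ is \emph{isotropic} if $\bC_0\se=\lambda(\tr\se)I+2\mu\se$. It has the pressure and shear speeds $c_P>c_S$ and the corresponding metrics,
\[
c_P^2=\frac{\lambda+2\mu}{\rho_0},\qquad c_S^2=\frac{\mu}{\rho_0},\qquad g_P=c_P^{-2}dx^2,\qquad g_S=c_S^{-2}dx^2 .
\]
The uniqueness theory for such media compares two isotropic media. It leaves open whether an anisotropic body can produce exactly the same data as an isotropic one. For the scalar wave equation this does happen, since one may change variables inside $\Omega$. Our first theorem states that it does not happen in elasticity, under the assumption that
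\begin{equation}\label{eq:convex}
\text{some $\varphi\in C^\infty(\ol\Omega)$ has positive definite Hessian with respect to both $g_P$ and $g_S$.}
\end{equation}

\begin{thm}\label{thm:global}
Let $m_0$ be an isotropic medium satisfying \eqref{eq:convex}. If $m$ is any medium with $\Lambda_m=\Lambda_{m_0}$, then $m=m_0$.
\end{thm}

Condition \eqref{eq:convex} holds whenever the two speeds are $C^1$-close to constants. It also holds, with $\varphi=e^{L|x|^2}$ and $L$ large, for smooth radial speeds in a ball that satisfy the Herglotz condition $\p_r(r/c)>0$. Theorem \ref{thm:global} is the case $\Omega_+=\ol\Omega$ of the following local result.

\begin{thm}\label{thm:local}
Let $\varphi\in C^\infty(\R^3)$, $\Omega_+=\{x\in\ol\Omega\,;\,\varphi(x)>0\}$ and $\Sigma=\p\Omega\cap\Omega_+$. Let $m_0$ be a medium that is isotropic in $\Omega_+$, and assume that $\varphi$ has positive definite Hessian in $\Omega_+$ with respect to $g_P$ and $g_S$. If $m$ is any medium such that
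\[
\Lambda_mg=\Lambda_{m_0}g\ \text{ on }\Sigma\times(0,\infty)\quad\text{for all }g\in C_c^\infty(\Sigma\times(0,\infty);\R^3),
\]
then $m=m_0$ in $\Omega_+$.
\end{thm}

Outside $\Omega_+$ both media are arbitrary. For instance, suppose that $m_0$ is isotropic near $x_0\in\p\Omega$ and that $\p\Omega$ is strictly convex at $x_0$ for $g_P$ and $g_S$. Then measurements on any neighbourhood of $x_0$ in $\p\Omega$ determine the medium near $x_0$. To see this, take a defining function $b$ with $\Omega=\{b<0\}$ and put $\varphi=e^{Lb}-1-\epsilon|x-x_0|^2+\epsilon'$, choosing in turn $L$ large, $\epsilon$ small and $\epsilon'$ small.

\subsection{Discussion and relation to earlier work}

For two isotropic media, the wave speeds and the density were recovered under geometric assumptions by Rachele \cite{Ra00,Ra03}. Local results under convexity assumptions like ours are due to Stefanov, Uhlmann and Vasy \cite{SUV} and to Bhattacharyya \cite{Bh}. Recent work on the isotropic problem includes the rigidity of homogeneous Lam\'e systems \cite{ISY}, static uniqueness \cite{OAI}, and uniqueness at fixed frequency and in finite time \cite{DDDZ}. In all these results both media are isotropic.

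For anisotropic media there are uniqueness theorems for piecewise constant tensors and for piecewise analytic tensors with symmetries \cite{HNZ,CNO}. There are also travel time results for transversely isotropic media \cite{HUV,Zo}, and boundary determination for generic tensors \cite{ISSW}. Closest to the present paper are the works on the \emph{linearization} of our problem. Yang and Zhai \cite{YZ} treat transversely isotropic perturbations of a homogeneous isotropic medium. Lassas, Ma, Oksanen, Salo and Zhai \cite{LMOSZ} treat general perturbations of such a medium in a scattering setting. For an inhomogeneous background, de Hoop, Saksala, Uhlmann and Zhai \cite{HSUZ} relate the linearized problem to tensor tomography. Theorems \ref{thm:global} and \ref{thm:local} concern the nonlinear problem, with an inhomogeneous background and a perturbation of arbitrary size and type. We do not treat the case where both media are anisotropic in $\Omega_+$, and we use measurements for all positive times.

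Our starting point is the Bukhgeim--Klibanov method \cite{BK}, in the form developed for progressing waves by Rakesh and Salo \cite{RS} and carried over to curved backgrounds by Ma and Salo \cite{MS}. In \cite{MS} the difference of the coefficients appears as a source multiplied by a wave. A Carleman weight built from a strictly convex function singles out the leading term of that wave, and the other terms are absorbed. Two waves are combined to close the estimate.

Two things prevent a direct application here. First, the medium $m$ may have multiple characteristics of any kind, so that no Carleman estimate or wave expansion is available for it. Second, shear waves are needed (see Step 2 in the proof of Lemma \ref{lem:algebra}), but in an inhomogeneous medium a shear front is preceded by pressure waves.

We therefore apply the Carleman estimate and the wave expansion to $m_0$ only, at complex frequencies, and we divide the weight between two waves $u$ and $v$. Let $f=m-m_0$, and normalize $\varphi$ so that its maximum on $\supp f$ is zero. We arrange that $u$ and $v$ are bounded by $e^{\theta\sigma\varphi}$ and $e^{(1-\theta)\sigma\varphi}$. Equality of the data says that a term linear in $f$, which carries the full weight $e^{\sigma\varphi}$, is bounded by a quadratic term, in which each copy of $f$ carries only a part of the weight. Since $f$ is flat at the edge of its support, the quadratic term can be absorbed for suitable large $\sigma$. The linear term determines all components of $f$. At frequencies tangent to the level sets of $\varphi$ it degenerates, and we deal with this by an anisotropic rescaling.

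Several other ingredients are borrowed. The use of a quadratic remainder together with interpolation goes back to Stefanov and Uhlmann \cite{SU}, and the use of exponential weights along a convex foliation to Uhlmann and Vasy \cite{UV}. The waves $u,v$ are variants of H\"ormander's quasimodes \cite[Chapter 26]{Ho}, corrected by duality as in \cite{KSU}. Carleman estimates for the Lam\'e system through a principally scalar system are classical, see \cite{EINT}.

The paper is arranged as follows. Section \ref{sec:freq} passes to the frequency domain. Section \ref{sec:carleman} contains the Carleman estimate and the construction of the waves. Section \ref{sec:algebra} gives an algebraic lemma, and Section \ref{sec:recovery} proves Theorem \ref{thm:local}. Boundary determination is proved in Appendix \ref{app:boundary}.

\section{The problem in the frequency domain}\label{sec:freq}

From now on the assumptions of Theorem \ref{thm:local} are in force, and we write
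\[
f=m-m_0=(\tilde\bC,\tilde\rho).
\]
We use a rotation invariant norm on such pairs, scaled so that $|f|\le1$. All products are extended complex bilinearly. We write $a\odot b=\frac12(ab^T+ba^T)$, $[a,b,c]=\det(a,b,c)$ and $\bC(\se,\se')=\tr((\bC\se)\se')$.

For $0<h\le1$ and $z\in\C\setminus[0,\infty)$ let
\[
a_m(u,v)=\int_\Omega\big(h^2\bC(\nabla^su,\nabla^sv)-z\rho\,u\cdot v\big)\,dx,\qquad \mathcal B=a_m-a_{m_0}.
\]
We call $u\in H^1(\Omega;\C^3)$ an \emph{$m$-wave} if $a_m(u,\psi)=0$ for all $\psi\in H_0^1$. There is a unique $m$-wave with given boundary values. Put $[u]=|u|+h|\nabla u|$. If $z$ is bounded and non-real, then for $w\in H_0^1$ and any medium
\begin{equation}\label{eq:resolvent}
\|[w]\|_{L^2}\lesssim|\Im z|^{-1}\sup\big\{|a_m(w,\psi)|\,;\,\psi\in H_0^1,\ \|[\psi]\|_{L^2}\le1\big\}.
\end{equation}
Indeed, the imaginary part of $a_m(w,\bar w)$ controls $\|w\|^2$, and then the real part controls $\|h\nabla w\|^2$ by Korn's inequality.

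Write $z=h^2\omega^2$ with $\Im\omega>0$, multiply \eqref{eq:wave} by $e^{i\omega t}$ and integrate in $t$. We find that the time-harmonic Dirichlet-to-Neumann maps of $m$ and $m_0$ agree on $\Sigma$. Let $u,v$ be $m_0$-waves whose boundary values have compact support in $\Sigma$, and let $u'$ be the $m$-wave with the same boundary values as $u$. Then $a_m(u',v)=a_{m_0}(u,v)=a_{m_0}(u',v)$, that is,
\begin{equation}\label{eq:alessandrini}
\mathcal B(u',v)=0.
\end{equation}

The next lemma is the only place where the equation for $m$ is used in the interior.

\begin{lem}\label{lem:quadratic}
Let $z$ be bounded and non-real, and let $u,v$ be as above. Then
\[
|\mathcal B(u,v)|\lesssim|\Im z|^{-1}\,\big\||f|[u]\big\|_{L^2(\Omega)}\,\big\||f|[v]\big\|_{L^2(\Omega)}.
\]
\end{lem}

\begin{proof}
The function $w=u'-u\in H_0^1$ satisfies $a_m(w,\psi)=-\mathcal B(u,\psi)$ for $\psi\in H_0^1$. Hence $\|[w]\|\lesssim|\Im z|^{-1}\||f|[u]\|$ by \eqref{eq:resolvent}. By \eqref{eq:alessandrini} we have $\mathcal B(u,v)=-\mathcal B(w,v)$, and the claim follows.
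\end{proof}

We will also need the following fact, which is proved in Appendix \ref{app:boundary}.

\begin{prop}\label{prop:boundary}
The difference $f$ vanishes to infinite order on $\Sigma$.
\end{prop}

\section{Carleman estimates and special solutions}\label{sec:carleman}

In this section $V'\Subset V\subset\R^3$ are bounded open sets. We assume that near $\ol V$ the medium $m_0$ is smooth and isotropic and $\varphi$ is strictly convex for $g_P$ and $g_S$. The parameters satisfy
\[
\sigma\ge\sigma_0,\qquad \tau:=h\sigma\le1,\qquad |z|\asymp1,
\]
where $\sigma_0$ is large. We write $\|\cdot\|_n$ for the semiclassical $H^n$ norm.

Put $q_j(x,\xi)=c_j^2\,\xi\cdot\xi-z$ and $Q_j=-h^2\Delta_{g_j}-z$ for $j\in\{P,S\}$. The operator $\mathcal L=-\rho_0^{-1}h^2\divr\bC_0\nabla^s-z$ has semiclassical principal symbol $q_SI+(c_P^2-c_S^2)\xi\xi^T$. Let $\mathcal N$ be the semiclassical differential operator with symbol
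\begin{equation}\label{eq:cofactor}
q_PI-(c_P^2-c_S^2)\xi\xi^T.
\end{equation}
The product of the two symbols is $q_Pq_SI$. Therefore
\[
\mathcal M:=\mathcal L\mathcal N=Q_PQ_SI+h\mathcal R,
\]
where $\mathcal R$ is a semiclassical differential operator of order three.

\begin{lem}\label{lem:solvability}
For every $G\in L^2(V;\C^3)$ there is a solution of $\mathcal MY=G$ in $V$ with
\[
\|e^{-\sigma\varphi}Y\|_{H^4_h(V')}\lesssim h^{-1}\|e^{-\sigma\varphi}G\|_{L^2(V)}.
\]
\end{lem}

\begin{proof}
A superscript $\varphi$ denotes conjugation, $Q^\varphi=e^{\sigma\varphi}Qe^{-\sigma\varphi}$. Let $w\in C_c^\infty(V)$. We first take all metric quantities with respect to $g_j$, and write $Q_j^\varphi=A_1+iA_2$ with $A_1,A_2$ symmetric. The constant $z$ does not contribute to the commutator, and integration by parts gives
\begin{align*}
\|Q_j^\varphi w\|^2&\ge(i[A_1,A_2]w,w)\\
&=4h\tau\int\big(\Hess\varphi(h\nabla w,h\nabla\bar w)+\tau^2\Hess\varphi(\nabla\varphi,\nabla\varphi)|w|^2\big)+O(h^3\tau)\|w\|^2.
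\end{align*}
Pairing $Q_j^\varphi w$ with $w$ shows that
\[
|z|\,\|w\|^2\lesssim\|Q_j^\varphi w\|\,\|w\|+\|h\nabla w\|^2+\tau^2\big\||d\varphi|w\big\|^2.
\]
These two estimates and the ellipticity of the Laplacian yield
\begin{equation}\label{eq:scalar}
h\sigma^{1/2}\|w\|_2\lesssim\|Q_j^\varphi w\|.
\end{equation}

Next, $c_P^2q_S-c_S^2q_P=-(c_P^2-c_S^2)z$ is bounded away from zero. Together with ellipticity this gives $\|w\|_4\lesssim\|Q_S^\varphi w\|_2+\|Q_P^\varphi w\|_2$. Apply \eqref{eq:scalar} to $Q_S^\varphi w$ with $j=P$, and to $Q_P^\varphi w$ with $j=S$. We obtain
\[
h\sigma^{1/2}\|w\|_4\lesssim\|Q_P^\varphi Q_S^\varphi w\|+\|Q_S^\varphi Q_P^\varphi w\|\lesssim\|(\mathcal M^t)^\varphi w\|+h\|w\|_3,
\]
where $\mathcal M^t$ is the transpose. The last term is absorbed when $\sigma_0$ is large. The Hahn--Banach theorem now gives $Y$ with the stated bound in $L^2(V)$, and interior elliptic regularity gives the bound in $H^4_h(V')$.
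\end{proof}

We now construct the waves. Let $x_*\in V'$. We say that $(k,p)\in\C^3\times\C^3$ is \emph{admissible at $x_*$, of type $j\in\{P,S\}$ and weight $\theta\in[\frac14,\frac34]$}, if
\begin{equation}\label{eq:admissible}
|k|+|p|\lesssim1,\qquad |k\cdot k|\gtrsim1,\qquad |\Im k+\theta\tau\,d\varphi(x_*)|\lesssim(h\tau)^{1/2},
\end{equation}
and if $p\in\C k$ when $j=P$, while $p\cdot k=0$ when $j=S$. Its \emph{frequency} is $z_0=c_j(x_*)^2\,k\cdot k$. Constants below depend on those in \eqref{eq:admissible}.

\begin{lem}\label{lem:waves}
Let $(k,p)$ be admissible, and let $B$ be a sufficiently small ball of fixed radius centred at $x_*$. There are $\Theta\in C^\infty(\ol B)$ and $a\in C_c^\infty(B;\C^3)$, with uniformly bounded derivatives, such that
\begin{gather}
\Theta=k\cdot(x-x_*)+O(|x-x_*|^2),\qquad a(x_*)=p+O(h),\label{eq:leading}\\
\Im\Theta+\theta\tau(\varphi-\varphi(x_*))\ge c\tau|x-x_*|^2-O(h),\qquad c>0.\label{eq:peak}
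\end{gather}
Whenever $|z-z_0|\le h^{11}$, the equation $\mathcal Lu=0$ has a solution in $V'$ of the form
\begin{equation}\label{eq:form}
u=e^{\theta\sigma\varphi(x_*)}e^{i\Theta/h}a+r,\qquad \big\|e^{-\theta\sigma\varphi}[r]\big\|_{L^2(V')}\lesssim h^{10}+h^{-1}e^{-c\sigma}.
\end{equation}
If $(k,p)$ depends with bounded derivatives on a parameter in a small ball, then so do $\Theta$ and $a$, and \eqref{eq:leading} may be differentiated in the parameter.
\end{lem}

\begin{proof}
We use the coordinates $y=\exp_{x_*}^{-1}(x)$ of the metric $g_j$. Then $y=x-x_*+O(|x-x_*|^2)$, and the first derivatives of $g_j$ vanish at $y=0$. We look for an approximate solution of $\mathcal MY_0=0$, with $z=z_0$, of the form $Y_0=e^{i\Theta/h}\sum_{n\le12}h^nb_n$.

The phase should satisfy $q_j(x,d\Theta)=0$. If $j'$ is the other type, then $q_{j'}(x,d\Theta)=z_0(c_{j'}^2/c_j^2-1)$ is bounded away from zero. Since $\mathcal M$ is principally scalar, the $b_n$ should then satisfy linear transport equations along the vector field $\p_\xi q_j(x,d\Theta)$, with matrix terms of order zero. Choose $i$ with $|k_i|\gtrsim1$. On the non-characteristic plane $\{y_i=0\}$ we prescribe $\Theta=k\cdot y$, $b_0=b$ and $b_n=0$ for $n\ge1$, and we take the root with $d\Theta(0)=k$. The matrix \eqref{eq:cofactor}, evaluated at $(x_*,k)$, acts on $p$ as multiplication by $\mp(c_P^2-c_S^2)\,k\cdot k$. We let $b$ be $p$ divided by this number.

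Note that $|\Im k|\lesssim\tau$, because $h\le\tau$. We solve the equations approximately, in one of two ways. Let $n_0$ be a large integer.

\emph{Case $\tau>h^{1/2}$.} We solve the equations in formal power series in $y$ and truncate. This leaves errors $O(|y|^{n_0})$. The Taylor coefficients of $\Theta$ are rational functions of $k$ with real coefficients, and their denominators are powers of $k_i$.

\emph{Case $\tau\le h^{1/2}$.} For real $k$ the equations have exact smooth solutions near $y=0$, with $\Theta$ real, and these depend smoothly on $k$. For complex $k$ we replace each solution by its Taylor polynomial of order $n_0$ in the variable $k$, centred at $\Re k$. The equations are polynomial in $k$ and in the derivatives of the unknowns, so they hold up to errors $O(\tau^{n_0})$.

In both cases the quadratic Taylor terms of $\Theta$ in $y$ vanish, because the metric has no linear terms. Moreover
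\[
\Im\Theta=\Im k\cdot y+O(\tau|y|^3).
\]
We add to this $\theta\tau$ times the expansion $\varphi-\varphi(x_*)=d\varphi(x_*)\cdot y+\frac12\Hess_{g_j}\varphi(y,y)+O(|y|^3)$. By \eqref{eq:admissible} the linear term of the sum is $O((h\tau)^{1/2}|y|)$, and this is at most a small multiple of $\tau|y|^2$ plus $O(h)$. This proves \eqref{eq:peak} on a small ball $B$.

Multiply $Y_0$ by a cutoff in $C_c^\infty(B)$ that equals one near $x_*$, and define $a$ by $e^{i\Theta/h}a=\mathcal NY_0$ with $z=z_0$. Then \eqref{eq:leading} holds. By \eqref{eq:peak},
\[
|e^{-\theta\sigma(\varphi-\varphi(x_*))}e^{i\Theta/h}|\lesssim e^{-c\sigma|x-x_*|^2}.
\]
In the first case $\sigma>h^{-1/2}$, so the errors $O(|y|^{n_0})$ contribute $O(h^{n_0/4})$. In the second case the errors are $O(h^{n_0/2})$. The cutoff contributes $O(e^{-c\sigma})$ with a new $c>0$, and replacing $z_0$ by $z$ contributes $O(h^{11})$. Thus
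\[
\|e^{-\theta\sigma(\varphi-\varphi(x_*))}\mathcal MY_0\|_{L^2(V)}\lesssim h^{11}+e^{-c\sigma}.
\]
We correct $Y_0$ by Lemma \ref{lem:solvability}, with $\theta\sigma$ in place of $\sigma$. Applying $e^{\theta\sigma\varphi(x_*)}\mathcal N$ to the result gives \eqref{eq:form}. The last statement is clear from the construction.
\end{proof}

\section{An algebraic lemma}\label{sec:algebra}

Here $c_P>c_S>0$ are constants and $\gamma=c_P^2/c_S^2$. The rescaling in Section \ref{sec:recovery} may degenerate the Euclidean product, so we work with $\langle a,b\rangle=a\cdot Jb$, where $J$ is a symmetric matrix of rank $2$ or $3$. We write $N(\eta)=\langle\eta,\eta\rangle$. Fix $\zeta\in\C^3\setminus\{0\}$, and assume that $N(\zeta)\ne0$ if $J$ has rank $2$.

A \emph{pair of type $jj'$} consists of $\eta,\eta'\in\C^3$ with
\[
\eta-\eta'=\zeta,\qquad z:=c_j^2N(\eta)=c_{j'}^2N(\eta')\ne0.
\]
The \emph{polarizations} of $\eta$ are the multiples of $\eta$ for type $P$, and the vectors $p$ with $\langle p,\eta\rangle=0$ for type $S$. Let $D$ be a symmetric bilinear form on complex symmetric matrices and let $\varrho\in\C$. We say that $(D,\varrho)$ \emph{annihilates} the pair if
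\begin{equation}\label{eq:annihilate}
D(\eta\odot p,\eta'\odot p')=\varrho z\langle p,p'\rangle
\end{equation}
for all polarizations $p$ of $\eta$ and $p'$ of $\eta'$. For pairs of type $PS$, the vector $\eta$ lies on the irreducible quadric
\[
\mathcal Q=\{\eta\in\C^3\,;\,\gamma N(\eta)=N(\eta-\zeta)\}.
\]
Pairs of type $PP$ or $SS$ have the form $\eta=e+\zeta/2$, $\eta'=e-\zeta/2$ with $\langle e,\zeta\rangle=0$. We call them \emph{regular} if $N(e)\ne0$.

\begin{lem}\label{lem:algebra}
Suppose that $(D,\varrho)$ annihilates the $PS$ pairs for a Zariski dense set of $\eta\in\mathcal Q$, one regular $PP$ pair, and one regular $SS$ pair. Then $D=0$ and $\varrho=0$.
\end{lem}

\begin{proof}
Put $r=\varrho c_P^2$ and $\beta=(\gamma-1)/2$. Define the symmetric matrix $S=S(\eta)$ by $a\cdot Sb=D(\eta\odot\eta,a\odot b)$. Its entries are quadratic forms in $\eta$, and it determines $D$. The symmetry of $D$ gives
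\begin{equation}\label{eq:gradient}
4S\eta=\nabla_\eta(\eta\cdot S\eta).
\end{equation}
We abbreviate $N=N(\eta)$. By density and homogeneity, the assumption on $PS$ pairs says that
\begin{equation}\label{eq:PS}
(S\eta'-rNJ\eta)\times J\eta'=0\quad\text{if }\eta'=\eta+s\zeta,\ s\ne0,\ N(\eta')=\gamma N.
\end{equation}

\emph{Step 1: consequences of \eqref{eq:PS}.} We first show that there are a quadratic form $\phi$ and a constant matrix $L$ with
\begin{equation}\label{eq:two}
(S-\phi J)\zeta=(\zeta\cdot\eta)L\eta,\qquad (S-\phi J)\eta=N(r\eta-\beta L\eta),
\end{equation}
where $L=0$ and $r=0$ if $N(\zeta)\ne0$.

Suppose that $N(\zeta)\ne0$. Choose a basis with $e_1\in\C\zeta$ and $J=\diag(1,1,\iota)$, $\iota\in\{0,1\}$. Write $\eta=be_1+y$ with $y=(0,y_2,y_3)$. For generic $\eta$ there are two choices $\eta'_\pm=\pm b'e_1+y$ in \eqref{eq:PS}, where $b'^2=\gamma b^2+(\gamma-1)N(y)$. Hence $S\eta_\pm'-rNJ\eta=(\phi\pm b'\phi_1)J\eta'_\pm$ for some numbers $\phi,\phi_1$. Subtracting and adding these equations gives
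\[
Se_1=\phi e_1+\phi_1Jy,\qquad Sy=rNJ\eta+\phi Jy+b'^2\phi_1e_1.
\]
In particular $\phi=S_{11}$ and $\phi_1y_2=S_{12}$. The relation $y\cdot Se_1=e_1\cdot Sy$ becomes the polynomial identity
\[
S_{12}\,\big(2N(y)-\gamma N\big)=r\,b\,y_2\,N.
\]
The quadratic form $2N(y)-\gamma N$ is coprime to $N=b^2+N(y)$ and is not a multiple of $by_2$. Therefore $r=0$ and $\phi_1=0$, which gives \eqref{eq:two} with $L=0$.

Suppose that $N(\zeta)=0$. Then $J$ is invertible and we may take $J=I$. Now $s=\beta N/(\zeta\cdot\eta)$, so $\eta'$ is parallel to $v=(\zeta\cdot\eta)\eta+\beta N\zeta$. The components of $v$ have no common factor, since $v$ vanishes only on $\C\zeta$. Thus \eqref{eq:PS} implies $Sv-rN(\zeta\cdot\eta)\eta=\phi v$ for a quadratic form $\phi$. Equivalently,
\[
(\zeta\cdot\eta)\big((S-\phi)\eta-rN\eta\big)=-\beta N(S-\phi)\zeta.
\]
As $N$ and $\zeta\cdot\eta$ are coprime, \eqref{eq:two} follows.

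We continue with both cases together. The symmetry of $S$ and \eqref{eq:two} give
\begin{equation}\label{eq:sym}
(\zeta\cdot\eta)\,\eta\cdot L\eta=N\,\zeta\cdot(r\eta-\beta L\eta).
\end{equation}
Hence $L=lI+L_a$ with $l\in\C$ and $L_a$ antisymmetric, and $\eta\cdot S\eta=N(\phi+(r-\beta l)N)$. Inserting this and \eqref{eq:two} in \eqref{eq:gradient}, we find
\[
2\phi J\eta=N(\nabla\phi+4\beta L_a\eta).
\]
So $\phi=qN$ for a constant $q$, and then $L_a=0$. Now \eqref{eq:sym} gives $l=r-\beta l$. It follows that the symmetric matrix $S-qNJ-l\eta\eta^T$ annihilates $\eta$ and $\zeta$. It is therefore equal to $c\,(\zeta\times\eta)(\zeta\times\eta)^T$, and $c$ is constant because the components of $\zeta\times\eta$ have no common factor. We have proved that
\begin{equation}\label{eq:kernel}
\begin{aligned}
D(\eta\odot p,\eta'\odot p')={}&q\langle\eta,p\rangle\langle\eta',p'\rangle+\tfrac l2\big(\langle\eta,\eta'\rangle\langle p,p'\rangle+\langle\eta,p'\rangle\langle p,\eta'\rangle\big)\\
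&+\tfrac c2\big([\zeta,\eta,\eta'][\zeta,p,p']+[\zeta,\eta,p'][\zeta,p,\eta']\big)
\end{aligned}
\end{equation}
for all vectors $\eta,p,\eta',p'$. Here $r=l(\gamma+1)/2$, and $l=0$ if $N(\zeta)\ne0$.

\emph{Step 2: the remaining three constants.} For a pair $e\pm\zeta/2$, the last term of \eqref{eq:kernel} equals $-\frac c2[\zeta,e,p][\zeta,e,p']$.

If $N(\zeta)=0$, we use the $SS$ pair with $p=\zeta$ and with a polarization $p'$ such that $\zeta\cdot p'\ne0$. Then \eqref{eq:annihilate} reads $l/2=r/\gamma$. Together with $r=l(\gamma+1)/2$, this gives $l=0$. So $l=r=0$ in all cases.

The $PP$ pair now gives $qN(\eta)N(\eta')=0$, so $q=0$. Finally, consider the $SS$ pair. The vectors $\zeta$ and $e$ are independent, and neither $\eta$ nor $\eta'$ is orthogonal to all of $\C^3$. The polarization plane of $\eta$ does not contain $\eta$, so it differs from the span of $\zeta$ and $e$, and the same holds for $\eta'$. Choosing $p$ and $p'$ outside this span gives $c=0$.
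\end{proof}

\section{Recovery of the medium}\label{sec:recovery}

In this section we prove Theorem \ref{thm:local}. Assume, for a contradiction, that $f$ does not vanish identically in $\Omega_+$. Extend $f$ by zero outside $\ol\Omega$. By Proposition \ref{prop:boundary}, $f$ is then smooth in $\{\varphi>0\}$. We subtract a positive constant from $\varphi$, keeping the sets $\Omega_+$ and $\Sigma$ unchanged, so that
\[
\max_{\supp f}\varphi=0.
\]
Let $K=\supp f\cap\{\varphi=0\}$. Critical points of $\varphi$ in $\Omega_+$ are strict local minima, and points of $K$ are not isolated in $\supp f$. Hence $d\varphi\ne0$ on $K$.

Fix $d>0$ so small that $\ol\Omega\cap\{\varphi\ge-3d\}\subset\Omega_+$ and $d\varphi\ne0$ on $\supp f\cap\{\varphi\ge-2d\}$. Let $\chi$ be a smooth function of $\varphi$, with $0\le\chi\le1$, equal to $1$ for $\varphi\ge-d$ and to $0$ for $\varphi\le-2d$. After extending $\lambda,\mu,\rho_0$ smoothly, we may apply Section \ref{sec:carleman} with neighbourhoods $V'\Subset V$ of $\ol\Omega\cap\{\varphi\ge-2d\}$.

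\subsection{The choice of the parameters}

Define
\[
A(s)=\sup|f|e^{s\varphi},\qquad F=A(\sigma)^{-1}\chi e^{\sigma\varphi}f.
\]
We have $A(s)=e^{-o(s)}$ as $s\to\infty$, because $\supp f$ meets $\{\varphi=0\}$. For large $\sigma$ it follows that $F\in C_c^\infty(\R^3)$ has supremum norm one, and that $F$ is exponentially small outside any fixed neighbourhood of $K$.

We analyze $F$ by wave packets. Put $\eps=h^{2/5}$ and $\delta=h^{3/5}$. Fix $\beta\in C_c^\infty(\{|\eta|<1\})$ with $\int\beta=1$, let $\check\beta(y)=\int e^{iy\cdot\eta}\beta(\eta)\,d\eta$, and set
\[
T(x,\xi)=\delta^{-3}\int F(x')\,e^{i\xi\cdot(x'-x)/h}\,\check\beta\Big(\frac{x'-x}\delta\Big)\,dx'.
\]
Then $|T|\lesssim1$. We also write $\mathsf r(\xi)=(|\xi|^2+\tau^2)^{1/2}$.

\begin{lem}\label{lem:scale}
There is a sequence of parameters $(\sigma,h)$, with $\sigma\to\infty$ and $\tau=h\sigma\le1$, along which $\log(1/h)=o(\sigma)$ and
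\begin{gather}
A(\theta\sigma)A((1-\theta)\sigma)=O(h^\infty)A(\sigma)\quad\text{uniformly for }\tfrac14\le\theta\le\tfrac34,\label{eq:gain}\\
\sup\big\{|T(x,\xi)|\,;\,x\in\R^3,\ \tfrac13\le\mathsf r(\xi)\le3\big\}\gtrsim h^{11/5}.\label{eq:lower}
\end{gather}
\end{lem}

\begin{proof}
The function $M=\log A$ is convex, with $M(0)\le0$ and $M(s)=o(s)$. Since $f$ is smooth near $K$ and vanishes in $\{\varphi>0\}$, we have $|f|\lesssim|\varphi|^n$ for every $n$. Hence $-M(s)/\log s\to\infty$. Put
\[
\Delta(s)=M(s)-2M(s/2).
\]
Then $0\le\Delta(s)=o(s)$, and telescoping gives $-M(s)=\sum_{n\ge1}2^{-n}\Delta(2^ns)$. It follows that $\Delta(s)/\log s$ is unbounded as $s\to\infty$. For each $s$ in a sequence along which this ratio tends to infinity, let $\sigma=2^ns$, where $n\ge0$ maximizes $2^{-n}\Delta(2^ns)$. Writing $\Delta=\Delta(\sigma)$, we obtain
\begin{equation}\label{eq:doubling}
\Delta(2\sigma)\le2\Delta,\qquad \Delta/\log\sigma\to\infty,\qquad \Delta=o(\sigma).
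\end{equation}

For $\frac12\le\theta\le\frac34$, convexity gives
\[
M(\theta\sigma)\le\theta M(\sigma),\qquad M((1-\theta)\sigma)\le2(1-\theta)M(\sigma/2)=(1-\theta)(M(\sigma)-\Delta).
\]
By symmetry in $\theta$ and $1-\theta$, we get
\begin{equation}\label{eq:gain2}
A(\theta\sigma)A((1-\theta)\sigma)\le e^{-\Delta/4}A(\sigma),\qquad \tfrac14\le\theta\le\tfrac34.
\end{equation}

Next we bound the derivatives of $F$. Each $x\in\supp(\chi f)$ is the vertex of a cone of fixed size on which $\varphi\ge\varphi(x)$. On this cone $|f|\le A(s)e^{-s\varphi(x)}$ for all $s\ge0$. Interpolating on the cone between $C^0$ and a high $C^n$ norm, we see that for any $0<\kappa<\frac12$ the derivatives of $f$ up to order two at $x$ are $O_\kappa\big((A(s)e^{-s\varphi(x)})^{1-\kappa}\big)$. Take $s=\sigma/(1-\kappa)$. By convexity and \eqref{eq:doubling},
\[
(1-\kappa)M(s)\le(1-2\kappa)M(\sigma)+\kappa M(2\sigma)=M(\sigma)+\kappa\Delta(2\sigma)\le M(\sigma)+2\kappa\Delta.
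\]
Therefore $\|F\|_{C^2}\lesssim_\kappa\sigma^2e^{2\kappa\Delta}$.

Let $1=\sum_{n\ge0}\pi_n$ be an even Littlewood--Paley partition, with $\pi_0$ supported in $\{|\xi|\le2\sigma\}$ and $\pi_n$ in $\{2^{n-1}\sigma\le|\xi|\le2^{n+1}\sigma\}$ for $n\ge1$. Since $\|F\|_\infty=1$, there is an $n$ with $\|\pi_n(D)F\|_\infty\ge2^{-n-1}$. We define $h=2^{-n}/\sigma$. If $n\ge1$, then $\|\pi_n(D)F\|_\infty\lesssim h^2\|F\|_{C^2}$, so $2^n\lesssim_\kappa e^{2\kappa\Delta}$. As $\kappa$ is arbitrary, \eqref{eq:doubling} gives $\log(1/h)=o(\Delta)$. In particular $\log(1/h)=o(\sigma)$, and \eqref{eq:gain2} implies \eqref{eq:gain}.

Finally, $T(\cdot,\xi)=(2\pi)^3\beta((-hD-\xi)/\eps)F$. Consequently
\[
\pi_n(D)F=(2\pi\eps)^{-3}\int\pi_n(D)T(\cdot,\xi)\,d\xi,
\]
and only points with $\frac13\le\mathsf r(\xi)\le3$ contribute. The operators $\pi_n(D)$ are uniformly bounded on $L^\infty$, and $2^{-n}\ge h$. This proves \eqref{eq:lower}.
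\end{proof}

All limits below are taken along this sequence or a subsequence. Note that $e^{-c\sigma}=O(h^\infty)A(\sigma)$ for every $c>0$.

\subsection{A dominant point in phase space}

Let $\mathcal U$ be a compact neighbourhood of $K$ on which $d\varphi\ne0$, and put $\nu=d\varphi/|d\varphi|$. For $x\in\mathcal U$ define
\[
\alpha(x,\xi)=\big((\xi\cdot\nu)^2+\tau^2+h^{2/3}\big)^{1/2},\qquad E(x,\xi)=I+(\alpha-1)\nu\nu^T.
\]
The number $\alpha$ is the size of the angle between the level sets of $\varphi$ and the waves that we will use at $(x,\xi)$. For a pair $G=(G_{\bC},G_\rho)$ of the same kind as $f$, let
\[
E^\sharp G=\big(G_{\bC}(E\,\cdot\,E,\ E\,\cdot\,E),\ G_\rho\big).
\]
For bounded $\xi$ we have $h^{4/3}|G|\lesssim|E^\sharp G|\lesssim|G|$.

Choose $(x_*,\xi_*)$ to maximize
\[
\operatorname{dist}\big(\mathsf r(\xi),\{\tfrac14,4\}\big)^{40}\,\big|E(x,\xi)^\sharp T(x,\xi)\big|
\]
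over $x\in\mathcal U$ and $\frac14\le\mathsf r(\xi)\le4$. Write $\alpha_*$ and $E_*$ for the values at this point, and put $\mathfrak n=|E_*^\sharp T(x_*,\xi_*)|$.

Outside any fixed neighbourhood of $K$ we have $T=O(h^\infty)$. So by \eqref{eq:lower} the maximum is $\gtrsim h^4$. It follows that $\mathfrak n\gtrsim h^4$, that $\operatorname{dist}(x_*,K)\to0$, and that the distance of $\mathsf r(\xi_*)$ from $\{\frac14,4\}$ is $\gtrsim h^{1/10}$. If $|x-x_*|+|\xi-\xi_*|\le h^{7/20}$, then $E^{-1}E_*=I+O(h^{1/60})$, because $\alpha\ge h^{1/3}$. Maximality therefore gives
\begin{equation}\label{eq:dominant}
|E_*^\sharp T(x,\xi)|\lesssim\mathfrak n\qquad\text{for }|x-x_*|+|\xi-\xi_*|\le h^{7/20}.
\end{equation}

Any Schwartz function $\psi$ is a superposition of the functions $e^{i\eta\cdot(\,\cdot\,-y)}\check\beta(\,\cdot\,-y)$, with a coefficient that decreases rapidly in $(y,\eta)$. Testing $F$ against these functions, suitably rescaled, gives the values $T(x_*+\delta y,\xi_*+\eps\eta)$ up to unimodular factors. We use \eqref{eq:dominant} for $|y|+|\eta|\le h^{-1/20}$, and $|T|\lesssim1$ elsewhere. This yields
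\begin{equation}\label{eq:pairing}
\Big|\delta^{-3}\int E_*^\sharp F(x)\,e^{i\xi_*\cdot(x-x_*)/h}\,\psi\Big(\frac{x-x_*}\delta\Big)\,dx\Big|\lesssim\mathfrak n\,\|\psi\|_{\mathcal S},
\end{equation}
where $\|\cdot\|_{\mathcal S}$ is a fixed Schwartz seminorm.

We now pass to the limit. Use a convergent sequence of orthonormal frames with $e_3=\nu(x_*)$, and write $\xi=(\xi',\xi_3)$ and $\tau_*=\tau|d\varphi(x_*)|$. Then $E_*=\diag(1,1,\alpha_*)$. Put
\[
Z(\xi)=\xi-i\tau\,d\varphi(x_*)=(\xi',Z_3),\qquad Z_3=\xi_3-i\tau_*.
\]
Along a subsequence,
\[
x_*\to x_0\in K,\quad \alpha_*\to\alpha_0,\quad E_*^{-1}Z(\xi_*)\to\zeta=(\zeta',\zeta_3),\quad \mathfrak n^{-1}E_*^\sharp T(x_*,\xi_*)\to(D,\varrho),
\]
and $|(D,\varrho)|=1$. Let $J=\diag(1,1,\alpha_0^2)$. If $\alpha_0>0$ then $\zeta_3\ne0$. If $\alpha_0=0$ then $\zeta'$ is real with $|\zeta'|\ge\frac14$, so $N(\zeta)\ne0$. We are thus in the setting of Section \ref{sec:algebra}, with the speeds $c_P(x_0)$ and $c_S(x_0)$.

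\subsection{The limiting identities}

\begin{lem}\label{lem:limit}
Let $(\eta,\eta')$ be a pair of type $jj'$. Suppose that there are vectors $k_1(\xi),k_2(\xi)$, defined for $|\xi-\xi_*|\le\eps$ and with uniformly bounded derivatives, such that
\begin{enumerate}
\item[(a)] $k_1+k_2=Z(\xi)$ and $c_j(x_*)^2\,k_1\cdot k_1=c_{j'}(x_*)^2\,k_2\cdot k_2$;
\item[(b)] $|\Im k_1+\theta\tau\,d\varphi(x_*)|\lesssim(h\tau)^{1/2}$ for some $\theta=\theta(\xi)\in[\frac14,\frac34]$;
\item[(c)] $E_*^{-1}k_1(\xi_*)\to\eta$.
\end{enumerate}
Then $(D,\varrho)$ annihilates $(\eta,\eta')$.
\end{lem}

\begin{proof}
We have $E_*^{-1}k_2(\xi_*)\to-\eta'$, and $|k_l\cdot k_l|\gtrsim1$ for $l=1,2$. Let $p,p'$ be polarizations of $\eta,\eta'$. We choose polarizations $p_1(\xi),p_2(\xi)$ for $k_1,k_2$, with bounded derivatives, such that $E_*^{-1}p_1(\xi_*)\to p$ and $E_*^{-1}p_2(\xi_*)\to p'$. For type $P$ we take a multiple of $k_l$. For type $S$ we take
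\[
p_1=E_*p-\frac{k_1\cdot E_*p}{k_1\cdot k_1}\,k_1,
\]
and likewise for $p_2$. Then $(k_1,p_1)$ and $(k_2,p_2)$ are admissible, with weights $\theta_1=\theta$ and $\theta_2=1-\theta$ and with the same frequency $z_0$.

\emph{Step 1: the identity for fixed $\xi$.} Choose $z=z_0\pm ih^{11}$ so that $|\Im z|\ge h^{11}$. Let $u_l$ be the solutions given by Lemma \ref{lem:waves}, with phases $\Theta_l$ and amplitudes $a_l$ supported in a ball $B\subset\{\varphi>-d\}$. They satisfy $\|e^{-\theta_l\sigma\varphi}[u_l]\|_{L^2(V')}\lesssim1$.

On the support of $d\chi$ we have $e^{\theta_l\sigma\varphi}\le e^{-\sigma d/4}$. By \eqref{eq:resolvent} there are $w_l\in H^1_0(\Omega)$ such that $\chi u_l+w_l$ is an $m_0$-wave in $\Omega$ and
\[
\|[w_l]\|_{L^2}\lesssim h^{-11}e^{-\sigma d/4}=O(h^\infty)A(\sigma).
\]
These waves have boundary values with compact support in $\Sigma$, and
\[
\big\||f|[\chi u_l+w_l]\big\|_{L^2}\lesssim A(\theta_l\sigma).
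\]
Lemma \ref{lem:quadratic} and \eqref{eq:gain} give $\mathcal B(\chi u_1+w_1,\chi u_2+w_2)=O(h^\infty)A(\sigma)$. On the left, the terms containing some $w_l$ are $O(h^\infty)A(\sigma)$. The terms containing a remainder from \eqref{eq:form} are $O(h^{10})A(\sigma)$, because $|f|e^{\sigma\varphi}\le A(\sigma)$. Dividing by $A(\sigma)$, we obtain, uniformly in $\xi$,
\begin{equation}\label{eq:identity}
\int e^{i\Phi/h}\big(F_{\bC}(\se_1,\se_2)+z_0F_\rho\,a_1\cdot a_2\big)\,dx=O(h^{10}),
\end{equation}
where
\[
\se_l=d\Theta_l\odot a_l-ih\nabla^sa_l,\qquad \Phi=\Theta_1+\Theta_2+i\tau(\varphi-\varphi(x_*)).
\]
By (a), \eqref{eq:leading} and \eqref{eq:peak},
\[
\Phi=\xi\cdot(x-x_*)+R(x,\xi),\qquad \Im\Phi\ge-O(h),
\]
where $R$ and all its $\xi$-derivatives are $O(|x-x_*|^2)$.

\emph{Step 2: averaging in $\xi$.} Multiply \eqref{eq:identity} by $h^{-3}\beta((\xi-\xi_*)/\eps)$ and integrate in $\xi$. The right-hand side becomes $o(\mathfrak n)$.

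If $B$ is small, then $|\p_\xi\Phi|\ge|x-x_*|/2$ in $B$. Each integration by parts in $\xi$ therefore gains a factor $h/(\eps|x-x_*|)$. So we may insert a cutoff to the region $|x-x_*|\le h^{11/20}$, with an error $O(h^\infty)$.

In this region put $x=x_*+\delta y$ and $\xi=\xi_*+\eps\vartheta$. The quantities $R/h$, $\eps/\alpha_*$, $|x-x_*|/\alpha_*$ and $h/\alpha_*^2$ all tend to zero. Hence, uniformly together with all derivatives in $(y,\vartheta)$,
\begin{gather*}
e^{iR/h}\to1,\qquad z_0\,a_1\cdot a_2\to c_j(x_0)^2N(\eta)\langle p,p'\rangle,\\
E_*^{-1}\se_1E_*^{-1}\to\eta\odot p,\qquad E_*^{-1}\se_2E_*^{-1}\to-\eta'\odot p'.
\end{gather*}
Note that $F_{\bC}(\se_1,\se_2)=(E_*^\sharp F)_{\bC}(E_*^{-1}\se_1E_*^{-1},E_*^{-1}\se_2E_*^{-1})$. After the integration in $\vartheta$, each component of $E_*^\sharp F$ is thus tested as in \eqref{eq:pairing}, against a function of $y$ that converges in $\mathcal S$ to a constant multiple of $\check\beta$. By \eqref{eq:pairing}, replacing these functions by their limits changes the result by $o(\mathfrak n)$. The function $\check\beta$ produces $E_*^\sharp T(x_*,\xi_*)$. Dividing by $\mathfrak n$ and taking the limit, we get
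\[
-D(\eta\odot p,\eta'\odot p')+\varrho\,c_j(x_0)^2N(\eta)\langle p,p'\rangle=0,
\]
which is \eqref{eq:annihilate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We construct enough families $k_1,k_2$ to apply Lemma \ref{lem:algebra}.

\emph{Pairs of type $PS$.} Let $\gamma_*=c_P(x_*)^2/c_S(x_*)^2$. Fix $\theta\in[\frac12,\frac34]$ and a real unit vector $\omega\in\R^2$, and put
\[
\theta'=\frac{1-\theta}{1-\theta+\gamma_*\theta},\qquad w=\theta'\xi_3-i\theta\tau_*,\qquad k_1=\Big(-\frac{\xi'}{\gamma_*-1}+\mathsf s\,\omega,\ w\Big),\qquad k_2=Z-k_1.
\]
The equation $\gamma_*k_1\cdot k_1=k_2\cdot k_2$ is equivalent to
\begin{equation}\label{eq:radius}
(\gamma_*-1)\mathsf s^2=\frac{\gamma_*}{\gamma_*-1}|\xi'|^2+(Z_3-w)^2-\gamma_*w^2.
\end{equation}
By the choice of $\theta'$,
\[
(Z_3-w)^2-\gamma_*w^2=\big(\gamma_*\theta^2-(1-\theta)^2\big)\Big(\tau_*^2+\frac{\gamma_*\theta'^2}{(1-\theta)^2}\,\xi_3^2\Big).
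\]
The right-hand side of \eqref{eq:radius} is therefore real and $\gtrsim1$. We let $\mathsf s(\xi)$ be the positive root. Then conditions (a) and (b) of Lemma \ref{lem:limit} hold.

As $\omega$ varies, the limits $\eta$ in (c) fill a circle of positive radius in $\mathcal Q$. It lies in the plane $\eta_3=\theta'\Re\zeta_3+i\theta\Im\zeta_3$, where $\theta'$ is now formed with $\gamma$. If $\zeta_3\ne0$, different $\theta$ give different planes, so these circles are Zariski dense in $\mathcal Q$.

If $\zeta_3=0$, then $\alpha_*\asymp h^{1/3}$ and $|\xi'|\gtrsim1$. In this case we take $\theta=\frac12$, add $t\alpha_*$ to $w$ for a fixed $t\in\R$, and again define $\mathsf s$ by \eqref{eq:radius}. Now $\Re\mathsf s\gtrsim1$ and $\Im\mathsf s=O(\alpha_*\tau)$. Since $\tau\le\alpha_*$, we have $\alpha_*\tau\le(\alpha_*^3\tau)^{1/2}\lesssim(h\tau)^{1/2}$, so (b) still holds. The limits fill circles in the planes $\eta_3=t$, and these are again Zariski dense in $\mathcal Q$.

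In both cases, removing the points with $N(\eta)=0$ preserves density.

\emph{Pairs of type $PP$ and $SS$.} If $\zeta'\ne0$, let $e(\xi)=(-\xi_2,\xi_1,0)/|\xi'|$. If $\zeta'=0$, then $|Z_3|\gtrsim1$, and we let $e(\xi)=(1,0,-\xi_1/Z_3)$. In both cases $e\cdot Z=0$, and $\Im e$ is a multiple of $e_3$ of size $o(\tau)$. Fix a real $s\ne0$ with $s^2+N(\zeta)/4\ne0$, and put
\[
k_1=Z/2+se,\qquad k_2=Z/2-se.
\]
Then (a) holds for both types, and (b) holds with $\theta=\frac12+o(1)$. The limit is a regular pair.

By Lemma \ref{lem:limit}, $(D,\varrho)$ satisfies the assumptions of Lemma \ref{lem:algebra}. Hence $(D,\varrho)=0$, which contradicts $|(D,\varrho)|=1$. Thus $f=0$ in $\Omega_+$.
\end{proof}

\appendix

\section{Boundary determination}\label{app:boundary}

We prove Proposition \ref{prop:boundary}. The method is the usual one of boundary layer solutions, compare \cite{HNZ,ISSW}.

Let $z<0$, and let $(x',t)$ be boundary normal coordinates near a point of $\Sigma$, with inner unit normal $\nu$. For real $\xi$ and $\psi\in C_c^\infty$, the $m$-wave with boundary values $e^{ix'\cdot\xi/h}\psi(x')$ has an asymptotic expansion
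\begin{equation}\label{eq:layer}
e^{ix'\cdot\xi/h}\sum_{n\ge0}h^nU_n(x',t/h),
\end{equation}
with $U_n$ exponentially decaying in the last variable. The $U_n$ are found successively from Dirichlet problems on the half-line. These problems are uniquely solvable, and the remainder is negligible, because $a_m$ is coercive for $z<0$.

The leading term solves the equation with coefficients frozen at $x'$. Regard $\xi$ as a tangent vector, put $\se=\xi\odot U+\nu\odot D_tU$ with $D_t=-i\p_t$, and let $W=(U,(\bC\se)\nu)$. The frozen equation is a first order system $D_tW=\mathcal S_mW$, where $\mathcal S_m$ is polynomial in $(\xi,z)$. If $\Gamma_m(\eta)p=\bC(\eta\odot p)\eta$ denotes the Christoffel matrix, the first row of the system reads
\begin{equation}\label{eq:row}
D_tU=\Gamma_m(\nu)^{-1}\big((\bC\se)\nu-\bC(\xi\odot U)\nu\big).
\end{equation}
For $m_0$ the decaying solutions are spanned by the modes $pe^{i\eta\cdot x}$, where
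\[
\eta=\xi+i\beta_j\nu,\qquad \beta_j=(\xi\cdot\xi-z/c_j^2)^{1/2},
\]
and $p$ is a polarization of type $j$. Let $\mathcal V_j(\beta_j)$ be the space of their Cauchy data $W(\eta,p)=(p,\bC_0(\eta\odot p)\nu)$.

\emph{Step 1: boundary values.} By the equality of the data and \eqref{eq:layer}, the decaying frozen solutions of the two media have the same Cauchy data. Hence $\mathcal V_P(\beta_P)\oplus\mathcal V_S(\beta_S)$ is invariant under $\mathcal S_m$. This is an algebraic condition on $(\xi,\beta_P,\beta_S)$, and it holds on a Zariski dense subset of the irreducible quadric
\[
c_P^2(\xi\cdot\xi-\beta_P^2)=c_S^2(\xi\cdot\xi-\beta_S^2).
\]
It therefore holds at generic complex points of this quadric, and for all choices of signs of $\beta_P$ and $\beta_S$. Taking intersections, we see that $\mathcal V_P(\beta_P)$ and $\mathcal V_S(\beta_S)$ are separately invariant.

By \eqref{eq:row}, the first component of $\mathcal S_mW(\eta,p)$ is $(\eta\cdot\nu)p-b(\eta,p)$, where
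\[
b(\eta,p)=\Gamma_m(\nu)^{-1}\tilde\bC(\eta\odot p)\nu
\]
is bilinear and symmetric. The invariance shows that, for all $\eta\in\C^3$, the vector $b(\eta,\eta)$ is parallel to $\eta$, and that $\eta\cdot b(\eta,p)=0$ if $p\cdot\eta=0$. The first property gives $2b(\eta,p)=(v\cdot\eta)p+(v\cdot p)\eta$ for some vector $v$. The second then gives $v=0$.

Thus $b=0$, and $W(\eta,p)$ is an eigenvector of $\mathcal S_m$ with eigenvalue $\eta\cdot\nu$. In other words, every mode $pe^{i\eta\cdot x}$ of $m_0$ solves the frozen equation for $m$ with the same $z$. Hence $\Gamma_m/\rho=\Gamma_{m_0}/\rho_0$. Since $b=0$ also gives $\Gamma_m(\nu)=\Gamma_{m_0}(\nu)$, we get $\rho=\rho_0$ and $\Gamma_m=\Gamma_{m_0}$. So $\tilde\bC(\se,\se)=0$ for all $\se=\eta\odot p$. These matrices fill the irreducible cubic $\{\det\se=0\}$, and therefore $\tilde\bC=0$. We have shown that $f=0$ on $\Sigma$.

\emph{Step 2: normal derivatives.} Suppose that $f=t^n(D,\varrho)(x')+O(t^{n+1})$ along $\Sigma$, with $n\ge1$. Insert in \eqref{eq:alessandrini} an $m$-wave and an $m_0$-wave of the form \eqref{eq:layer}, with tangential frequencies $\xi$ and $-\xi$. By Step 1, both leading terms are frozen solutions for $m_0$. Divide by $h^{n+1}$, let $h\to0$, and use that $\psi$ is arbitrary. For two modes of types $j,j'$ we obtain, at each point of $\Sigma$,
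\[
\big(D(\eta\odot p,\eta'\odot p')-\varrho z\,p\cdot p'\big)\int_0^\infty t^ne^{-(\beta_j+\beta_{j'})t}\,dt=0,
\]
where $\eta=\xi+i\beta_j\nu$ and $\eta'=\xi-i\beta_{j'}\nu$.

Dividing $\eta$ and $\eta'$ by $i(\beta_j+\beta_{j'})$, we get pairs in the sense of Section \ref{sec:algebra}, with $J=I$ and $\zeta=\nu$, which are annihilated by $(D,\varrho)$. For $\xi\ne0$ the $PP$ and $SS$ pairs are regular. The $PS$ pairs fill circles in the planes $\eta\cdot\nu=\beta_P/(\beta_P+\beta_S)$. This number varies with $|\xi|$, so they are Zariski dense in $\mathcal Q$. Lemma \ref{lem:algebra} gives $(D,\varrho)=0$. Induction on $n$ proves Proposition \ref{prop:boundary}. \qed

\end{document}
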